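\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\mA}{\mathsf{A}}
\newcommand{\mB}{\mathsf{B}}
\newcommand{\mC}{\mathsf{C}}
\newcommand{\con}{\mathfrak{m}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Stochastic stability in arbitrary dimension]{On stochastic stability of exponentially expansive maps in arbitrary dimension}
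\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $C^\infty$ maps, in any dimension, for which a path that stays small for $n$ steps in the past and in the future is exponentially small in $n$. Critical points and tangencies are allowed, and no invariant splitting is assumed. We prove that there are finitely many hyperbolic physical SRB measures whose convex hull contains every zero-noise limit. Under the one-sided form of the hypothesis these measures are absolutely continuous, their basins cover almost every point, and stochastic stability holds in the strong sense.
\end{abstract}

\maketitle

\section{Introduction}

Physical measures describe the statistics of typical orbits of a dynamical system, and stochastic stability means that this description survives a small noise. Existence, finiteness and stochastic stability of physical measures are the main themes of the program of Palis~\cite{Pa}. They are well understood for uniformly hyperbolic attractors in every dimension, and for large classes of maps with critical points in dimension one. The two theories use different tools: invariant cones in the first case, finiteness of the critical set in the second.

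In this paper we obtain these properties, in every dimension, from a single metric hypothesis which is shared by hyperbolic attractors and by one-dimensional Collet-Eckmann maps. The hypothesis concerns only the unperturbed map, does not mention its derivative, and is preserved by H\"older conjugacies.

To be precise, let $f$ be a $C^\infty$ self-map of a $d$-dimensional Riemannian manifold $M$, not necessarily invertible. Let $U\subset M$ be a non-empty open set with compact closure such that $f(\overline U)\subset U$. If $M$ is closed, we may take $U=M$. We say that $f$ is \emph{exponentially expansive} on $U$ if there are $C,\delta,\lambda>0$ such that for every continuous path $\gamma$ in $U$ and every $n\ge0$,
\begin{equation}\label{E}
\max_{0\le j\le 2n}\diam f^j(\gamma)\le\delta\quad\Longrightarrow\quad \diam f^n(\gamma)\le Ce^{-\lambda n}.
\end{equation}
This is a quantitative form of the continuum-wise expansiveness of Kato~\cite{Ka}. It is implied by its one-sided version
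\begin{equation}\label{Eplus}
\max_{0\le j\le n}\diam f^j(\gamma)\le\delta\quad\Longrightarrow\quad \diam \gamma\le Ce^{-\lambda n}.
\end{equation}

Put $I=[-1,1]$. A \emph{random perturbation} of $f$ consists of
\begin{itemize}
\item a $C^\infty$ map $F:M\times I^D\to M$ such that $F(\cdot,0)=f$ and $\partial_\omega F(x,0)$ is surjective for all $x\in\overline U$;
\item probability densities $\theta_\eps$ on $I^D$, bounded uniformly in $\eps>0$.
\end{itemize}
It defines the Markov chains $x_{n+1}=F(x_n,\eps w_n)$, where the $w_n$ are independent with density $\theta_\eps$. The basic example is additive noise, uniformly distributed in a ball of radius $\eps$. The noise may be biased, and its support need not contain $0$. We call the perturbation \emph{thick} if, for some $c>0$, each $\theta_\eps$ is at least $c$ on some cube of side $c$. For small $\eps$ the chain has stationary probability measures carried by $U$, and $\mu_\eps$ denotes any one of them.

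The \emph{basin} of an invariant probability measure $\mu$ is the set of $x\in U$ for which $\frac1n\sum_{j<n}\delta_{f^j(x)}\to\mu$, and $\mu$ is \emph{physical} if its basin has positive volume. An ergodic measure is \emph{hyperbolic} if none of its Lyapunov exponents is zero; the value $-\infty$ is allowed. If it has $k$ positive exponents, we call it an \emph{SRB measure} when its lift to the space of backward orbits dominates a non-zero average of absolutely continuous measures on $k$-dimensional unstable discs. For diffeomorphisms this is the usual notion, except that we allow attracting cycles ($k=0$).

\begin{mainthm}
Let $f$ be a $C^\infty$ map which is exponentially expansive on $U$. Then there is a non-empty finite set $\cS$ of ergodic, hyperbolic, physical SRB measures such that the following hold.
\begin{enumerate}
\item[(i)] For every random perturbation, every weak star accumulation point of $\mu_\eps$ as $\eps\to0$ is a convex combination of the measures in $\cS$. In particular, if $f$ has only one physical measure $\mu$ in $U$, then $\mu_\eps\to\mu$.
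\item[(ii)] Assume \eqref{Eplus}. Then the measures in $\cS$ are absolutely continuous, with densities in $L^p$ for some $p>1$, and their basins cover almost all of $U$. If $f$ is topologically transitive on $\bigcap_nf^n(U)$, then $\cS$ has only one element. For every thick random perturbation, the $L^1$ distance from $\mu_\eps$ to the convex hull of $\cS$ tends to $0$ as $\eps\to0$.
\end{enumerate}
\end{mainthm}

The theorem applies to the following maps.
\begin{itemize}
\item Hyperbolic attractors satisfy \eqref{E}, and expanding maps satisfy \eqref{Eplus}. Both conditions pass from $g$ to $h\circ g\circ h^{-1}$ when $h$ is a H\"older homeomorphism of compact sets. So every $C^\infty$ map which is H\"older conjugate to an Anosov diffeomorphism or to an expanding map has SRB measures and is stochastically stable in the sense of (i).
\item In dimension one, \eqref{Eplus} follows from exponential shrinking of components. For rational maps whose Julia set is the sphere, and for topologically exact smooth interval maps with non-flat critical points, this property is equivalent to uniform hyperbolicity on periodic orbits and is weaker than the Collet-Eckmann condition~\cite{PRS,R}. It allows critical relations, so it does not imply growth of derivatives along all critical orbits.
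\item Condition \eqref{Eplus} passes to a Lipschitz quotient by a finite group, because small paths lift to small paths. So (ii) holds for Latt\`es maps of $\mathbb{CP}^k$, and for the endomorphisms of $\mathbb{CP}^k$ which are symmetric powers of the rational maps just mentioned. Their critical sets are hypersurfaces.
\item Both conditions are preserved by finite products. The perturbation need not respect the product structure, and may contain a systematic coupling of order $\eps$.
\end{itemize}

Stochastic stability of hyperbolic attractors is due to Kifer and Young~\cite{Ki,Y}. For interval maps with critical points it was proved in~\cite{KK,BeY,BaV} under conditions of Misiurewicz or Benedicks-Carleson type. Shen~\cite{Sh} proved strong stochastic stability assuming only the summability condition of exponent one, with no restriction on critical recurrence; see~\cite{Ji} for recent work on singular physical measures. Shen's paper is our starting point. As there, we derive tail estimates that are uniform in the noise from a hypothesis on $f$ alone, and we obtain strong stability from compactness in $L^1$. In real or complex dimension one, the existence of absolutely continuous invariant measures under shrinking of components was proved in~\cite{PR,RS}.

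In higher dimension, the results that we know either treat particular constructions, such as the H\'enon-like attractors in~\cite{BeV}, or use a dominated splitting, as in the applications in~\cite{CY}, or assume expansion and slow recurrence along random orbits with uniform tails~\cite{AA,AV}. For $C^\infty$ diffeomorphisms, SRB measures were constructed in~\cite{Bu,BCS,BOB} from hypotheses on the growth of derivatives along Lebesgue typical orbits. Here such growth is part of the conclusion.

Let us also say what is not proved. The Main Theorem does not contain the theorem of~\cite{Sh}, which allows $C^3$ maps and subexponential growth. Some rate is needed in \eqref{Eplus}, as the quadratic maps without physical measure in~\cite{HK} show. Under \eqref{E} alone we do not prove that the basins cover almost all of $U$. We expect the H\'enon-like attractors of~\cite{BeV} to satisfy \eqref{E}, but we have not verified this.

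The binding argument of~\cite{Sh} compares a random orbit with one of finitely many critical orbits, and it is not available when the critical set has positive dimension. We replace it by an induction on the dimension of unstable discs. Suppose that a $k$-dimensional disc stays regular under iteration, and let it depend on parameters. As long as the resulting family of discs is thin, it is essentially polynomial of bounded degree. So either it stays thin for \emph{all} parameters, or for \emph{most} parameters it produces a regular disc of dimension $k+1$ (Theorem~\ref{thm:box}). When the parameter is a coordinate on a $(k+1)$-dimensional disc, \eqref{E} excludes the first alternative, and this gives a growth lemma in every dimension (Theorem~\ref{thm:growth}). When the parameters are the noise, the second alternative can occur at most $d$ times, and the first allows us to switch the noise off. The remaining deterministic problem is solved by Theorem~\ref{thm:srb}.

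The use of charts in which all iterates have bounded $C^r$ norm, and of polynomial approximation, goes back to Yomdin~\cite{Yom}; it was applied to SRB measures in~\cite{Bu,BCS,BOB}. Growth lemmas come from the theory of standard pairs~\cite{CD}. The last section adapts the Hopf argument and the absolute continuity argument of Pesin theory~\cite{PS}.

The paper is organized as follows. In \S\ref{sec:prel} we state the three intermediate theorems and prove some elementary lemmas. The Main Theorem is deduced from them in \S\ref{sec:main}. Theorems~\ref{thm:box} and~\ref{thm:growth} are proved in \S\ref{sec:box} and \S\ref{sec:growth}, and Theorem~\ref{thm:srb} in \S\S\ref{sec:normal}--\ref{sec:srb}.

\section{Preliminaries and statement of results}\label{sec:prel}

\subsection{Notations}
Embed $M$ in $\R^N$, and use the maximum norm on all Euclidean spaces. Compose $F$ with the retraction of a thin tube $\widetilde U\subset\R^N$ onto $U$, and extend the result to a map $\R^N\times I^D\to\R^N$ with bounded derivatives of all orders. We keep the notations $F$ and $f=F(\cdot,0)$. Then \eqref{E} holds for paths in $\widetilde U$, with other constants $C$ and $\delta$. For $x\in\widetilde U$, the image of $Df(x)$ lies in $T_{f(x)}M$. A basin has positive volume in $\widetilde U$ if and only if it has positive volume in $U$.

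The number $\eps\ge0$ is always small, so that $F(\widetilde U\times\eps I^D)$ lies in a fixed compact set $X\subset U$. We assume $\delta,\lambda\le1$, we fix $L\ge1$ with $e^L\ge3+\sup\|Df\|$, and we put $\beta=\lambda/4$. By the chain rule and induction on $q$, if $x_{j+1}=F(x_j,\omega_j)$ with $|\omega_j|\le\eps$, then the partial derivatives with respect to $(x_0,\omega_0,\dots,\omega_{n-1})$ satisfy
\begin{equation}\label{eq:comp}
|\partial^\alpha x_n|\le C_qe^{Lqn},\qquad |\alpha|=q\ge1.
\end{equation}

We write $\Leb$ for normalized Lebesgue measure on a cube, $\con(B)=\inf_{|v|=1}|Bv|$ for a linear map $B$, and
$$[u]_r=\max_{1\le|\alpha|\le r}\sup|\partial^\alpha u|,\qquad \|u\|_r=\sum_{|\alpha|\le r}\frac{\sup|\partial^\alpha u|}{\alpha!}.$$
The second norm is submultiplicative. For $u$ defined on $I^n$ we have the elementary interpolation inequalities
\begin{gather}
[u]_r\le C_r\Big(\sup|u|+\max_{|\alpha|=r}\sup|\partial^\alpha u|\Big),\label{eq:int1}\\
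[u]_1\le C\big(\diam u(I^n)\big)^{1/2}\quad\text{if }[u]_2\le1.\label{eq:int2}
\end{gather}
The constants do not depend on $n$, since a derivative of order at most $r$ involves at most $r$ variables. Fix a decreasing sequence $0<\delta_r<\delta/(4N)$ such that, for maps $u$ of at most $d$ variables and $|\omega|\le\eps$,
\begin{equation}\label{eq:deltar}
[u]_r\le2\delta_r\quad\Longrightarrow\quad\|D_xF(u,\omega)\|_r\le e^L.
\end{equation}

A coordinate projection $\pi:\R^N\to\R^k$ is \emph{adapted} to a $k$-plane $V$ if $|v|\le N|\pi v|$ on $V$. One exists, by Cramer's rule applied to a maximal minor. The letters $C$ and $c$ denote positive constants which may change from line to line.

\subsection{Families of orbits and their depth}
Fix $r\ge2$ and $0\le k\le d$. A \emph{$k$-family} is a finite or infinite sequence $G=(G_j)_{j\ge0}$ of $C^r$ maps $I^k\to U$ such that
$$G_{j+1}(p)=F(G_j(p),\omega_j(p)),\qquad|\omega_j(p)|\le\eps.$$
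It is \emph{frozen from time $b$} if $\omega_j$ does not depend on $p$ for $j\ge b$. A sequence of maps $G$ is \emph{$h$-regular at time $n$} if
$$[G_j]_r<\delta_r\ \text{ for all }j\le n,\qquad\text{and}\qquad \con(DG_n)>e^{-h}\ \text{ everywhere}.$$
A \emph{chart at $p$} is a $C^r$ embedding $\phi:I^k\to\operatorname{int}I^k$ with $\phi(0)=p$, $[\phi]_r<1$ and $[\log|\det D\phi|]_1<1$. The \emph{depth} of $p$ at time $n$ is
$$\dep_n(p)=\inf\{h\ge0: G\circ\phi\text{ is $h$-regular at time $n$ for some chart $\phi$ at $p$}\}\in[0,\infty].$$
It is upper semicontinuous in $p$ and in $G$, so the sets defined by it are Borel. For $k=0$ it vanishes.

When $\eps=0$ we put $V_j=\im DG_j(p)$. For $i\le j$, we denote by $\cN_{i,j}:\R^N/V_i\to\R^N/V_j$ the map induced by $Df^{j-i}(G_i(p))$.

\subsection{Three intermediate theorems}
Fix $m\ge1$ and $r\ge2^{m+4}$. For integers $n_0\ge\ell\ge1$ and $1\le P\le\ell^2$ put
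$$\Lambda=e^{L\ell},\qquad\eta=\Lambda^{-10},\qquad n_i=n_0+i\ell,\qquad W=I^P,$$
and assume $\eps\le\eta^2$. An \emph{unfolding} is a sequence of $C^r$ maps $G_j:I^k\times W\to\widetilde U$, $0\le j\le n_m$, such that
$$G_{j+1}(p,s)=F(G_j(p,s),\omega_j(s))\quad\text{for }j\ge n_0.$$
Here each coordinate of each $\omega_j(s)\in\eps I^D$ is either constant or of the form $\eps s_a$, and each index $a$ occurs at most once. A point $(p,s^*)$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $G(\cdot,s^*)$ is a $k$-family, for which $\dep_{n_i}(p)<\beta\ell$ for $0\le i\le m$;
\item[(A2)] there is a chart $\phi$ at $p$ such that $G(\phi(\cdot),s^*)$ is $\beta\ell$-regular at time $n_0$, and
$|\partial_y^\alpha\partial_s^\gamma\, G_j(\phi(y),s)|\le\eta^{2|\gamma|}$ for $j\le n_0$ and $1\le|\alpha|+|\gamma|\le r$.
\end{enumerate}
For $\Theta\ge1$, a probability measure on a cube is \emph{$\Theta$-diffuse} if it gives mass at most $\Theta\tau$ to every Borel set that meets each line parallel to some fixed coordinate axis in length at most $\tau$.

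\begin{theo}\label{thm:box}
There are $C,c>0$, depending on $m$ and $r$, such that the following holds for all large $\ell$. The admissible points of any unfolding are covered, with multiplicity at most $C$, by the images of countably many embeddings
$$\Phi(y,s)=(\varphi(y,s),s),\qquad \varphi:I^k\times W\to\operatorname{int}I^k,$$
called \emph{boxes}. Each box has a \emph{terminal time} $n=n_i$, $1\le i\le m$, and a coordinate projection $\pi$, such that $\hG_j=G_j\circ\Phi$ has the following properties.
\begin{enumerate}
\item[(B1)] $[\varphi]_r\le\Lambda^{-1}$, $[\hG_j]_r\le\Lambda^{-1}$ for $j\le n$, and $[\log|\det\partial_y\varphi|]_1\le\Lambda^{-1/2}$.
\item[(B2)] $\pi\hG_n(y,s)=\mathrm{const}+\eta y$, and $|\partial^\alpha\hG_n|\le\Lambda^{-20}$ for $|\alpha|=r$.
\item[(B3)] If $i<m$, there is an index $a$ such that for every $\Theta$-diffuse measure $\bP$ on $W$,
$$(\Leb\times\bP)\{|\partial_{s_a}\hG_n|<\Lambda^{-15}\}\le\Theta e^{-c\ell}.$$
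\end{enumerate}
\end{theo}

We call a box \emph{full} if $i=m$, and \emph{stopped} otherwise. Two consequences will be used repeatedly. First, the Jacobian of a box varies by a factor at most $2$. Since the multiplicity is bounded, a bound for the proportion of a set in each box gives, up to a constant, a bound for its measure in the union of the boxes. The same holds in each slice $s=\mathrm{const}$.

Second, consider a stopped box, and fix all coordinates of $s$ except $s_a$. Call a cube in the variables $(y,s_a)$ \emph{good} if its half-side lies in $[\Lambda^{-27}/2,\Lambda^{-27}]$ and it contains a point where $|\partial_{s_a}\hG_n|\ge\Lambda^{-15}$. At that point, (B1) and (B2) give
$$|D\hG_n(v,\tau)|\ge\max(\eta|v|,\ \Lambda^{-15}|\tau|-|v|)\ge\Lambda^{-26}|(v,\tau)|.$$
By (B1), $\con(D\hG_n)\ge\Lambda^{-27}$ on the whole cube. Therefore
\begin{equation}\label{eq:good}
\text{on a good cube, rescaled to $I^{k+1}$, $\hG$ is $55L\ell$-regular at time $n$.}
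\end{equation}

\begin{theo}\label{thm:growth}
There are $K\ge1$ and $r_0\ge4$, and for each $r\ge r_0$ there are $C,c>0$, with the following property. Let $G$ be a $k$-family which is frozen from time $b$ and $h$-regular at time $b$, where $h\ge1$, $Kh\le\log(1/\eps)$ and $Kh\le b$. Then for all $n\ge b+Kh$ and $t\ge0$,
$$\Leb\{\dep_n>t\}\le Ce^{-ct}+C(n-b)e^{-ch}.$$
Under \eqref{Eplus} the assumption $Kh\le b$ can be omitted.
\end{theo}

Put $K'=2\lceil8/\lambda\rceil$. Consider a sequence of quadruples $(G,E,H,T)$, where $G$ is a $k$-family with $\eps=0$, $E\subset I^k$ is a Borel set, and $T\ge2H$ are integers with $H\to\infty$. We call the sequence \emph{tame} if there are $C_1,c_1>0$ such that, whenever $H\le i\le j\le T+5K'H$,
\begin{enumerate}
\item[(T1)] $\Leb\{\dep_j>t\}\le C_1e^{-c_1t}+H^{-5}$ for all $t\ge0$;
\item[(T2)] $\|\cN_{i,j}\|\le e^H$ at every point of $E$.
\end{enumerate}
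Its \emph{limit measures} are the weak star accumulation points of
\begin{equation}\label{eq:average}
\frac1{T-H}\sum_{H\le n<T}(G_n)_*(\Leb|E).
\end{equation}

\begin{theo}\label{thm:srb}
There are $r_1\ge r_0$ and a finite set $\cS$ of ergodic, hyperbolic, physical SRB measures, depending only on $f$ and $U$, such that for $r>r_1$ every limit measure of a tame sequence is a linear combination of measures in $\cS$.
\end{theo}

\subsection{Estimates of depth}

\begin{lemm}\label{lem:shrink}
Let $\gamma_0,\dots,\gamma_{2n}$ be paths in $\widetilde U$ of diameter at most $\delta/2$, with $\gamma_{j+1}(\tau)=F(\gamma_j(\tau),\omega_j(\tau))$ and $|\omega_j|\le\eps\le e^{-4Ln}$. Then $\diam\gamma_n\le Ce^{-\lambda n}$. Under \eqref{Eplus}, for paths in $U$, the same assumptions on $\gamma_0,\dots,\gamma_n$ give $\diam\gamma_0\le Ce^{-\lambda n}$.
\end{lemm}
\begin{proof}
We have $|\gamma_j-f^j\circ\gamma_0|\le C\eps e^{Lj}\le Ce^{-2Ln}$. For large $n$, apply \eqref{E} or \eqref{Eplus} to $\gamma_0$.
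\end{proof}

\begin{lemm}\label{lem:depth}
Let $G$ be a $k$-family and $i\le j$.
\begin{enumerate}
\item[(i)] If $\phi:I^k\to I^k$ is an embedding with $[\phi]_r\le1$ and $[\log|\det D\phi|]_1\le1$, then the depth of $\phi(y)$ for $G$ exceeds the depth of $y$ for $G\circ\phi$ by at most a constant.
\item[(ii)] If $G$ is frozen from time $i$, then $\dep_i\le\dep_j+L(j-i)$.
\item[(iii)] If $\dep_j(p)<\infty$, then $|DG_i(p)v|\le e^{\dep_j(p)}|DG_j(p)v|$. If moreover $j\le2i$ and $\eps\le e^{-4L(j-i)}$, then
$$|DG_i(p)v|\le Ce^{\dep_j(p)-\lambda(j-i)/2}|DG_j(p)v|.$$
\end{enumerate}
\end{lemm}
\begin{proof}
For (i), compose $\phi$ with a chart at $y$ and shrink the domain by a constant factor. For (ii), use the same chart at both times. For (iii), let $G\circ\phi$ be $h$-regular at time $j$. Then $\|D(G_i\circ\phi)\|\le1$. Under the additional assumptions, Lemma~\ref{lem:shrink} applied to segments gives $\diam G_i(\phi(I^k))\le Ce^{-\lambda(j-i)}$, and we use \eqref{eq:int2}.
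\end{proof}

\subsection{Covering lemmas}
Let $W$ be a cube or a point, and let $g:I^k\times W\to\R^k$ be $C^1$. A \emph{section of $g$ at $(p,s^*)$} is a $C^1$ map $\Phi(y,s)=(\varphi(y,s),s)$, with $\varphi:I^k\times W\to\operatorname{int}I^k$, such that $\varphi(0,s^*)=p$ and $g\circ\Phi(y,s)=g(p,s^*)+y$. It is an inverse branch of $\Pi(p,s)=(g(p,s),s)$, and $\Pi$ is locally injective near its image. Hence \emph{lifts are unique}: if two continuous $\Pi$-lifts of a map with connected domain agree at one point, and one of them lies in the image of a section, then they coincide.

\begin{lemm}\label{lem:cover}
Suppose that a section of $g$ is given at each point of a set $Z$. Then the images of countably many of these sections cover $Z$ with multiplicity at most $4^k$.
\end{lemm}
\begin{proof}
Assign to each section the half-open unit lattice cube $Q$ containing $g(p,s^*)$. The corresponding inverse branch is defined over $Q\times W$. Call two sections equivalent if they have the same $Q$ and their branches agree over $Q\times W$, and choose one section in each class. The chosen images cover $Z$. If two of them have the same $Q$ and intersect, then their branches agree over the convex intersection of their domains, so they are equivalent. At most $4^k$ cubes $Q$ are possible for the images containing a given point. The collection is countable because each image has positive measure.
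\end{proof}

Suppose that $\phi$ is a chart at $p$, that $G\circ\phi$ is $h$-regular at time $n$, and that $\pi$ is adapted to $\im DG_n(p)$. If $\zeta e^{2h}$ is small, the inverse function theorem gives $\psi:I^k\to I^k$ with $\psi(0)=0$ and
\begin{equation}\label{eq:straight}
\begin{gathered}
\pi G_n(\phi(\psi(y)))=\pi G_n(p)+\zeta y,\\
|\partial^\alpha\psi|\le C(\zeta e^{2h})^{|\alpha|}\quad(1\le|\alpha|\le r),\qquad[\log|\det D\psi|]_1\le C\zeta e^{2h}.
\end{gathered}
\end{equation}

\begin{lemm}\label{lem:cells}
For large $h$, the set $\{\dep_n\le h\}$ is covered, with multiplicity bounded in terms of $N$, by the images of countably many charts $\phi$ with the following properties: $G\circ\phi$ is $5h$-regular at time $n$; $|\partial^\alpha(G_j\circ\phi)|\le e^{-|\alpha|h}$ for $j\le n$ and $1\le|\alpha|\le r$; and $\pi G_n(\phi(y))=\mathrm{const}+e^{-4h}y$ for some coordinate projection $\pi$.
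\end{lemm}
\begin{proof}
Use \eqref{eq:straight} with $h+1$ in place of $h$ and $\zeta=e^{-4h}$. Then apply Lemma~\ref{lem:cover} to $g=e^{4h}\pi G_n$, for each $\pi$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

In this section we assume Theorems~\ref{thm:box}--\ref{thm:srb}. Fix an even integer $A\ge20K'$. For small $\eps>0$ put
$$J_0=\lceil60LK\rceil,\qquad\ell=\lfloor J_0^{-1}\log(1/\eps)\rfloor,\qquad h=55L\ell,\qquad b_k=A^kJ_0\ell.$$
Then $\eps\le\eta^2$ and $Kh\le b_0\le\log(1/\eps)\le b_0+J_0$. Fix $r>r_1$ so large that Theorem~\ref{thm:box} applies with $m=(A-2)A^kJ_0$ for all $k\le d$. Constants may depend on $A$, but not on $\eps$.

\subsection{Raising the dimension}\label{ss:pieces}
A \emph{$k$-piece} is a $k$-family $(G_j)_{j\le b}$, with $b_0\le b\le b_k$, which is $h$-regular at time $b$. It defines a law $P_G$ on sequences $(x_j)$: choose $p\in I^k$ uniformly, put $x_j=G_j(p)$ for $j\le b$, and continue with the Markov chain. We write $E_G$ for the expectation, and $P_x,E_x$ for the chain starting at $x\in U$. Note that $P_x$ is an average of the laws of $0$-pieces.

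Given a $k$-piece, put $n_0=2b_k$ and $n_m=b_{k+1}$, and condition on the noise at times $b\le j<n_0$. Let $s=(w_j)_{n_0\le j<n_m}$. Its law $\bP$ is $\Theta$-diffuse, with $\Theta$ independent of $\eps$, and the random orbit is an unfolding $G_j(p,s)$. Since $G_j$ does not depend on $s$ for $j\le n_0$, (A1) implies (A2). By Theorem~\ref{thm:growth}, applied for each fixed $s$, the points which are not admissible have probability at most $e^{-c\ell}$. We cover the others by boxes.

Consider a stopped box, with terminal time $n$ and index $a$. The map $G_n$ does not depend on the noise at times $\ge n$. Differentiating (B2), we see that $\varphi$ does not either. So $s_a$ is a coordinate of some $w_j$ with $j<n$. Fix the other coordinates of the noise before time $n$, and divide the domain of $(y,s_a)$ into equal cubes with half-side in $[\Lambda^{-27}/2,\Lambda^{-27}]$. By \eqref{eq:good}, \emph{each good cube is a $(k+1)$-piece}. In particular there are no stopped boxes when $k=d$, because $M$ contains no immersed disc of dimension $d+1$.

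\subsection{Zero-noise limits}
\begin{proof}[Proof of the Main Theorem (i)]
Put $\bar\mu=\sum_{\mu\in\cS}\mu$, and let $\psi:\R^N\to[0,1]$ be continuous. Let $\cE$ be the event that, for every $0\le k\le d$, the average of $\psi(x_j)$ over $0\le j<b_{k+1}/2$ exceeds $10/A$. Put
$$q_k=\limsup_{\eps\to0}\ \sup\{P_G(\cE):G\text{ is a $k$-piece}\},\qquad q_{d+1}=0.$$
We claim that
\begin{equation}\label{eq:rec}
q_k\le Cq_{k+1}+C\bar\mu(\psi).
\end{equation}

In a stopped box, the cubes which are not good have probability $O(e^{-c\ell})$, by (B3). The law of the noise vector containing $s_a$ is at most a constant times the uniform law. So the stopped boxes contribute at most $Cq_{k+1}$.

For the full boxes we switch the noise off. Let $G^0_j=G_{n_0+j}(\cdot,0)$, a family of true orbits. Let $E$ be the union of the sets $\varphi(I^k,0)$ over all full boxes, and put $H=2b_0$ and $T=b_{k+1}/2-n_0$. Then $T\ge2H$ and $n_0+T+5K'H\le n_m$. Let us check that any choice of these data along a sequence $\eps\to0$ is tame. Theorem~\ref{thm:growth} gives (T1), since discarding initial times does not increase depth. For (T2), let $n_0\le i<j\le n_m$ and $x_i=\hG_i(y,0)$. The derivative of $\hG_j$ with respect to $w_i$ at $(y,0)$ is bounded, by (B1). Modulo $\im\partial_y\hG_j$ it equals
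$$\eps\,Df^{j-i-1}(x_{i+1})\,\partial_\omega F(x_i,0).$$
Now $\partial_\omega F(x_i,0)$ maps onto $T_{x_{i+1}}M\supset\im Df(x_i)$, uniformly in $x_i$. So the normal derivative from time $i$ to time $j$ has norm at most $C/\eps\le e^H$.

In a full box, $|\hG_j(y,s)-\hG_j(y,0)|\le\ell^2\Lambda^{-1}\to0$ for all $j\le n_m$. The times $j<n_0+H$ form a fraction at most $8/A$ of the times $j<b_{k+1}/2$. So on $\cE$, for small $\eps$, the average of $\psi(G^0_j(\varphi(y,0)))$ over $H\le j<T$ exceeds $1/A$. By Markov's inequality, the contribution of the full boxes is at most a constant times the integral of $\psi$ against the measure \eqref{eq:average} for $G^0$. By Theorem~\ref{thm:srb}, the upper limit of this integral is at most $\bar\mu(\psi)$. This proves \eqref{eq:rec}, and hence $q_0\le C\bar\mu(\psi)$.

Now start the chain from $\mu_\eps$. Divide time into blocks successively, as follows. If the orbit starting at the current time is not in $\cE$, take a block on which the average of $\psi$ is at most $10/A$. Otherwise take a single step. The blocks have bounded length, so by stationarity $\mu_\eps(\psi)\le10/A+\sup_xP_x(\cE)$. Thus any accumulation point $\mu_0$ of $\mu_\eps$ satisfies
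$$\mu_0(\psi)\le10/A+C\bar\mu(\psi),$$
where $C$ depends on $A$ but not on $\psi$. The inequality extends to indicator functions of Borel sets. Letting $A\to\infty$, we obtain $\mu_0\ll\bar\mu$. As $\mu_0$ is $f$-invariant, it is a convex combination of the ergodic measures in $\cS$. In particular $\cS\neq\emptyset$.
\end{proof}

\subsection{Strong stochastic stability}
Let $t$ be large. Choose a finite collection $\cP_t$ of disjoint connected open subsets of $M$, of diameter at most $e^{-4t}$, which covers almost all of $X$. Let $\cK_t$ be the set of functions $u\ge0$ with $\int u\le1$, vanishing outside these sets, such that $u(x)\le u(x')\exp(e^{3t}|x-x'|)$ within each of them. It is a compact convex subset of $L^1$.

\begin{lemm}\label{lem:compact}
Let $G$ be a $d$-family and $n\ge1$. The total variation distance from $(G_n)_*\Leb$ to $\cK_t$ is at most $\Leb\{\dep_n>t\}$. For each Borel set $Z\subset X$,
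\begin{equation}\label{eq:UI}
\Leb(G_n^{-1}Z)\le\Leb\{\dep_n>t\}+Ce^{4dt}\vol(Z).
\end{equation}
\end{lemm}
\begin{proof}
For almost every $p$ with $\dep_n(p)\le t$, the point $G_n(p)$ lies in an element of $\cP_t$. By \eqref{eq:straight}, $G_n$ has an inverse branch through $p$ over this element, and the logarithm of its Jacobian is $e^{3t}$-Lipschitz. Distinct branches have disjoint images. The restriction of $\Leb$ to the union of these images is mapped by $G_n$ to an element of $\cK_t$. The inequality \eqref{eq:UI} follows from Lemma~\ref{lem:cells}.
\end{proof}

\begin{proof}[Proof of the Main Theorem (ii)]
Let $B\subset U$ be a forward invariant Borel set of positive volume. Let $\sigma:I^d\to U$ be a small coordinate cube about a density point of $B$, and put $G_j=f^j\circ\sigma$. Theorem~\ref{thm:growth}, with $b=0$, $\eps=0$ and $n/K$ in place of $h$, shows that for large $n$,
$$\Leb\{\dep_n>t\}\le Ce^{-ct}+Cne^{-cn/K},$$
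with constants independent of $\sigma$. Take $T=2H$, and let $E$ be the set of points of $\sigma^{-1}(B)$ with finite depth at time $T+5K'H$. On $E$ the planes $V_j$ are the tangent spaces of $M$, so $\cN_{i,j}=0$ for $i<j$. Hence the sequence is tame. By Lemma~\ref{lem:compact}, a subsequence of \eqref{eq:average} converges in total variation. Its limit is non-zero, is carried by $B$, and is a combination of measures in $\cS$.

It follows that $B$ cannot be the complement of the union of the basins, so this complement has volume zero. Taking for $B$ the basin of $\mu\in\cS$, we get $\mu(Z)\le Ce^{-ct}+Ce^{4dt}\vol(Z)$ for all large $t$. So $\mu(Z)\le C\vol(Z)^{c}$ for some $c>0$, and $\mu$ has a density in some $L^p$, $p>1$.

Next, fix $t$ so large that the branches in the proof of Lemma~\ref{lem:compact} fill half of $I^d$ for large $n$. They have bounded distortion, and $\Leb(\sigma^{-1}B)$ can be taken arbitrarily close to $1$. Since $\cP_t$ is finite, one of its elements lies in $\bigcap_nf^n(U)$ and is contained in $B$ up to a null set. Moreover, each iterate of $f$ has regular points in every cube, because finite depth has probability tending to $1$. Transitivity therefore forces any two basins to intersect, so that $\#\cS=1$.

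Finally, consider a thick perturbation, and return to \S\ref{ss:pieces}. For $k<d$ there is no full box. Indeed, since $\partial_\omega F$ is surjective, some coordinate $s_a$ of $w_{n_0}$ would satisfy $|\partial_{s_a}\hG_{n_0+1}(0,0)|\ge c\eps$, even modulo the $k$-plane $\im\partial_y\hG_{n_0+1}$. Varying only $s_a$, we would obtain a path of diameter at least $c\eps^2$, by \eqref{eq:int2}, whose first $n_m-n_0-1$ iterates under $f$ are small. Since $(A-2)\lambda>3$, this contradicts \eqref{Eplus}.

So stopped boxes cover at least half of the probability. In each of them, replace the law of the noise vector containing $s_a$ by the uniform law on the cube given by thickness. The new law is diffuse, and is at most a constant times the old one. By (B3), at least half of its mass lies in good cubes on which $(y,s_a)$ is uniformly distributed. Hence, for every bounded function $g\ge0$ of the orbit, $E_Gg\ge c\inf E_{G'}g$, where the infimum is over $(k+1)$-pieces. By induction there is $c_0\in(0,1)$ such that
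\begin{equation}\label{eq:doeblin}
E_xg\ge c_0\inf\{E_Gg:G\text{ is a $d$-piece}\}\qquad\text{for all }x\in U.
\end{equation}

Let $\psi$ be a Borel function with $|\psi|\le1$. Put $n_*=2b_d$, $S=\max_{u\in\cK_t}\int\psi u$, and $a_i=\sup_xE_x\psi(x_{in_*})$. For fixed $i\ge1$, Theorem~\ref{thm:growth} and Lemma~\ref{lem:compact} give $E_G\psi(x_{in_*})\le S+Ce^{-ct}+o(1)$ for all $d$-pieces, uniformly in $\psi$. Apply \eqref{eq:doeblin} to $g=a_{i-1}-E_{x_{n_*}}\psi(x_{(i-1)n_*})$. We get
$$a_i\le(1-c_0)a_{i-1}+c_0\big(S+Ce^{-ct}+o(1)\big).$$
As $\mu_\eps(\psi)\le a_i$ for all $i$, it follows that $\mu_\eps(\psi)\le S+Ce^{-ct}+o(1)$, uniformly in $\psi$. The measure $\mu_\eps$ is absolutely continuous, because $F(x,\cdot)$ is a submersion near $0$. By the Hahn-Banach theorem, its $L^1$ distance to $\cK_t$ is at most $Ce^{-ct}+o(1)$. Since $t$ is arbitrary, any sequence $\mu_\eps$ with $\eps\to0$ is precompact in $L^1$. Part (i) identifies its accumulation points.
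\end{proof}

\section{Construction of boxes}\label{sec:box}

In this section we prove Theorem~\ref{thm:box}. We need the following elementary inequality of Remez type.

\begin{lemm}\label{lem:remez}
Let $g\ne0$ be a polynomial of degree at most $r$ on $I^n$. Any $\Theta$-diffuse measure gives the set $\{|g|\le\tau\sup|g|\}$ mass at most $C_r\Theta n^{r+1}\tau^{1/r}$.
\end{lemm}
\begin{proof}
By Taylor's formula, $\sup|g|\le Cn^r\max_\alpha|\partial^\alpha g(u)|$ at every point $u$. Put $\vartheta=(Cn^r\tau)^{1/r}$; we may assume $\vartheta<1$. Let $|g(u)|\le\tau\sup|g|$. Passing from $g$ to its largest derivative at $u$, one differentiation at a time, we find $\gamma$ and $a$ with
$$\partial_a\partial^\gamma g(u)\ne0\qquad\text{and}\qquad|\partial^\gamma g(u)|\le\vartheta|\partial_a\partial^\gamma g(u)|.$$
So $u_a$ is within $r\vartheta$ of a complex root of the restriction of $\partial^\gamma g$ to the line through $u$ in direction $a$. For given $(\gamma,a)$, such points have mass at most $2r^2\vartheta\Theta$. There are at most $Cn^r$ pairs $(\gamma,a)$.
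\end{proof}

\subsection{Local coordinates}
Let $(p,s^*)$ be admissible. Put $x_i=G_{n_i}(p,s^*)$, and let $\pi_i$ be adapted to the $k$-plane $\im\partial_pG_{n_i}(p,s^*)$. Let $\iota_i$ be the inverse of $\pi_i$ on this plane, and put
\begin{equation}\label{eq:chi}
\chi_i(y,z)=x_i+\eta(\iota_iy+z),\qquad y\in\R^k,\quad z\in\ker\pi_i.
\end{equation}
In the coordinates $\chi_i$ and $\chi_{i+1}$, the $\ell$ steps from time $n_i$ take the form
\begin{equation}\label{eq:block}
(y,z)\longmapsto(\mA y+\mB z,\ \mC z)+R(y,z,s),\qquad|y|,|z|\le2,
\end{equation}
where $R$ and $D_{y,z}R$ vanish at $(0,0,s^*)$. We have $\|\mB\|,\|\mC\|\le C\Lambda$. By Lemma~\ref{lem:depth} (iii), $\|\mA^{-1}\|\le Ce^{\beta\ell-\lambda\ell/2}\le1/4$. By \eqref{eq:comp} and $\eps\le\eta^2$, the derivatives of $R$ of order $q\ge2$ are at most $C\Lambda^{10-9q}$, and $|\partial_{s_a}R|\le C\Lambda^{-9}$. As $P\le\ell^2$, it follows that
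\begin{equation}\label{eq:R}
|\partial^\alpha R|\le\Lambda^{-4-|\alpha|},\qquad0\le|\alpha|\le r.
\end{equation}

Let $\phi$ be the chart in (A2). Let $\psi$ be given by \eqref{eq:straight} for $G(\cdot,s^*)$ at time $n_0$, with $\zeta=\eta$. Note that $\eta e^{2\beta\ell}\le\Lambda^{-9}$. Put $\Phi_0(y,s)=(\phi(\psi(y)),s)$, and define $u_0$ by the case $i=0$ of
\begin{equation}\label{eq:ui}
G_{n_i}\circ\Phi_i(y,s)=\chi_i\big((y,0)+u_i(y,s)\big).
\end{equation}
Then $u_0$ and $\partial_yu_0$ vanish at $(0,s^*)$. By (A2), the derivatives of $u_0$ obey the bounds used above for $R$. So $u_0$ also satisfies \eqref{eq:R}.

\subsection{The graph transform}
Write $u=O_i(e)$ if $|\partial^\alpha u|\le C\Lambda^{-e-|\alpha|/2^i}$ for $0\le|\alpha|\le r$. Call a map $\Xi(y,s)$ \emph{$i$-flat} if its derivatives of each order $1\le q\le r$ are at most $C\Lambda^{-(q-1)/2^i}$. By the chain rule, if $u=O_i(e)$ and $\Xi$ is $i$-flat, then $u(\Xi(y,s),s)=O_i(e)$. The constants do not depend on $P$, because $s$ is left unchanged.

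Suppose that $i<m$ and that $\Phi_i$ has been constructed, with $\Phi_i(0,s^*)=(p,s^*)$ and $u_i=O_i(2)$. By \eqref{eq:block} and \eqref{eq:R},
\begin{equation}\label{eq:wv}
G_{n_{i+1}}\circ\Phi_i=\chi_{i+1}\big(\mA(y+w),\,v\big),\qquad w=u_i^y+\mA^{-1}(\mB u_i^z+R^y),\quad v=\mC u_i^z+R^z,
\end{equation}
where superscripts denote components and $R$ is evaluated at $((y,0)+u_i,s)$. Thus $w,v=O_i(1)$. For $y\in I^k$, the contraction principle gives a unique solution $\Psi(y,s)\in\frac12I^k$ of
\begin{equation}\label{eq:Psi}
\Psi=\mA^{-1}y-w(\Psi,s).
\end{equation}
Differentiating this equation, we see by induction on the order that $\Psi$ is $i$-flat. Moreover $\Psi(0,s^*)=0$ and
\begin{equation}\label{eq:DPsi}
\partial_y\Psi=(\mathrm{Id}+\partial_yw)^{-1}\mA^{-1}.
\end{equation}
Put $\Phi_{i+1}(y,s)=\Phi_i(\Psi(y,s),s)$. Then \eqref{eq:ui} holds for $i+1$, with
$$u_{i+1}=(0,v(\Psi,s))=O_i(1).$$

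If $i+1=m$, or if $\sup|u_{i+1}|>\Lambda^{-3}$, we stop and put $\Phi=\Phi_{i+1}$, $n=n_{i+1}$ and $\pi=\pi_{i+1}$. Otherwise, \eqref{eq:int1} and $r\ge2^{i+1}$ show that all derivatives of $u_{i+1}$ up to order $r$ are at most $C\Lambda^{-3}$. The geometric mean of this bound and the bound $O_i(1)$ gives $u_{i+1}=O_{i+1}(2)$, and we continue.

\subsection{Proof of Theorem~\ref{thm:box}}
There are at most $m$ steps, and all the maps $\Psi$ have bounded derivatives. By (A2) and \eqref{eq:straight}, $[\phi\circ\psi]_r$ and $[G_j\circ\Phi_0]_r$, for $j\le n_0$, are at most $C\Lambda^{-9}$. By \eqref{eq:comp} and \eqref{eq:ui}, so is $[G_j\circ\Phi_i]_r$ for $n_i\le j\le n_{i+1}\le n$. This gives the first two bounds in (B1). The third follows from \eqref{eq:straight} and \eqref{eq:DPsi}. Property (B2) follows from the form of the last $u_{i+1}$ and from $r\ge2^{m+4}$.

To prove (B3), suppose that we stop at $n=n_{i+1}<n_m$. By uniqueness of lifts, $\Phi(\cdot,s^*)$ coincides with the section obtained from (A1) and \eqref{eq:straight} at time $n$. So the estimate made for $u_0$ gives $|u_{i+1}(\cdot,s^*)|\le\Lambda^{-4}$. Since $\sup|u_{i+1}|>\Lambda^{-3}$, there are an index $a$ and a component $g$ of $\partial_{s_a}\hG_n$ with
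$$\sup|g|\ge\frac{\eta\Lambda^{-3}}{4P}\ge\Lambda^{-14}.$$
By (B2), $g$ differs from its Taylor polynomial of degree $r-2$ by at most $(k+P)^r\Lambda^{-20}\le\Lambda^{-19}$. Lemma~\ref{lem:remez}, with $\tau=4\Lambda^{-1}$, gives (B3).

Each $\Phi$ is a section of $\eta^{-1}\pi G_n$ at $(p,s^*)$. We conclude by applying Lemma~\ref{lem:cover} for each of the boundedly many pairs $(n,\pi)$.\qed

\section{Growth of discs}\label{sec:growth}

We prove Theorem~\ref{thm:growth} by induction on the dimension. It is trivial for $k=0$. Assume that it holds for some $k<d$, with constant $K_k$.

\subsection{Halving the depth}
\begin{prop}\label{prop:half}
There is $\widehat K\ge1$ such that the following holds for every large $r$, some $c=c(r)>0$, and all $h$ large in terms of $r$. Let $G$ be a $(k+1)$-family frozen from time $b$, with $\widehat Kh\le\log(1/\eps)$ and $\widehat Kh\le b$. Then
$$\Leb\{\dep_b\le h,\ \text{ and }\dep_j>h/2\text{ for all }b<j\le b+\widehat Kh\}\le e^{-ch}.$$
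Under \eqref{Eplus} the assumption $\widehat Kh\le b$ can be omitted.
\end{prop}
\begin{proof}
By Lemmas~\ref{lem:cells} and~\ref{lem:depth} (i), we may assume that $G$ is $5h$-regular at time $b$, with $|\partial^\alpha G_j|\le e^{-|\alpha|h}$ for $j\le b$ and $1\le|\alpha|\le r$. It then suffices to show that, outside a set of measure $e^{-ch}$, the depth is at most $h/3$ at some time in the stated range. Put
$$\ell=\Big\lfloor\frac h{200L}\Big\rfloor,\quad n_0=b+\lceil5K_kh\rceil,\quad m=\Big\lceil\frac{5000K_kL^2}\lambda\Big\rceil,\quad\widehat K=5K_k+m+1,$$
and $\rho=1/\lceil\eta^{-3}e^{L(n_0-b)}\rceil$. Then $\rho\ge e^{-6K_kLh}$. Note that $m$ and $\widehat K$ do not depend on $r$.

Divide the range of the last coordinate into intervals of length $2\rho$, and parametrize each affinely by $s\in I$. Each interval gives an unfolding with $P=1$. By the induction hypothesis, applied for each fixed $s$, (A1) holds outside a set of measure $e^{-ch}$.

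Let us show that (A1) implies (A2). Take a chart $\phi$ at $p$ for which $G(\phi(\cdot),s^*)$ is $\beta\ell$-regular at time $n_0$. In the variable $\tau=\eta^2(s-s^*)$, put $B_j(y,\tau)=G_j(\phi(y),s)$ and $\bar B_j(y,\tau)=B_j(y,0)$. For $j\le b$ and $r\ge6K_kL$, we have
$$\|B_j-\bar B_j\|_r\le C(\rho\eta^{-2}+e^{-rh})\le C\rho\eta^{-2}.$$
Here the mean value theorem is used for the derivatives of $G_j$ of order less than $r$, and the bound $e^{-rh}$ for those of order $r$. For $j\ge b$,
$$B_{j+1}-\bar B_{j+1}=\int_0^1D_xF\big(\bar B_j+\xi(B_j-\bar B_j),\omega_j\big)\,d\xi\ (B_j-\bar B_j).$$
Since $[\bar B_j]_r<\delta_r$, \eqref{eq:deltar} gives inductively $\|B_j-\bar B_j\|_r\le C\rho\eta^{-2}e^{L(j-b)}\le C\eta$ for $b\le j\le n_0$. So $[B_j]_r\le1$ for $j\le n_0$, which is (A2).

Apply Theorem~\ref{thm:box}. We claim that no box is full. Otherwise the paths $s\mapsto\hG_j(0,s)$, $0\le j\le n_m$, have diameter at most $2\Lambda^{-1}$. Lemma~\ref{lem:shrink}, with $n=m\ell$, shows that at time $b$ the diameter is at most $Ce^{-\lambda m\ell}\le Ce^{-24K_kLh}$. This uses the times $b-m\ell,\dots,b+m\ell$ under \eqref{E}, and only the times $\ge b$ under \eqref{Eplus}. On the other hand, the speed of the path at time $b$ is at least $e^{-5h}\rho$. By \eqref{eq:int2}, its diameter is at least $ce^{-10h}\rho^2\ge ce^{-22K_kLh}$. This is a contradiction for large $h$.

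So all boxes are stopped. By (B3), all but a proportion $e^{-ch}$ of the points of each box are centers of good cubes contained in its interior. By \eqref{eq:good} and Lemma~\ref{lem:depth} (i), these points have depth at most $55L\ell+C\le h/3$ at the terminal time.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:growth}}
We complete the induction with $K_{k+1}=4\widehat K$. Let $G$, $b$, $h$, $n$ and $t$ be as in the theorem, in dimension $k+1$. We may assume that $h$ and $t$ are large. Put
$$t'=\frac t{1+2L\widehat K},\qquad h_i=\min\Big(2h,\ t'+\frac{n-i}{2\widehat K}\Big)\quad(b\le i<n).$$
Discard the points within $e^{-h}$ of $\partial I^{k+1}$. For each $b\le i<n$, discard also the exceptional set of Proposition~\ref{prop:half} for time $i$ and depth $h_i$. The discarded measure is at most $C(n-b)e^{-ch}+Ce^{-ct'}$.

Any remaining point satisfies $\dep_b\le2h=h_b$. Let $i<n$ be maximal with $\dep_i\le h_i$. There is $j\in(i,i+\widehat Kh_i]$ with $\dep_j\le h_i/2$. If $j<n$, then $h_j\ge h_i-(j-i)/(2\widehat K)\ge h_i/2$, contrary to the maximality of $i$. So $j\ge n$. Then $n-i\le\widehat Kh_i$, which gives $h_i\le t'+h_i/2$, that is, $h_i\le2t'$. By Lemma~\ref{lem:depth} (ii),
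$$\dep_n\le\dep_j+L(j-n)\le t'+2L\widehat Kt'=t.$$
This completes the induction. The theorem holds with $K=K_d$.\qed

\section{Contraction in the normal direction}\label{sec:normal}

From now on $\eps=0$. We show that the weak bound (T2) improves to exponential contraction. Put
$$J_1=\lceil180L^2/\lambda\rceil,\qquad m=K'J_1,\qquad r_1=\max(r_0,2^{m+4}),$$
and let $r\ge r_1$.

\subsection{One scale}
\begin{prop}\label{prop:scale}
Let $\ell$ be large, $h=J_1\ell$ and $n\ge\ell$, and let $G$ be a $k$-family. Outside a set of measure $e^{-ch}$, every point such that
$$\dep_j<\beta\ell\quad\text{and}\quad\|\cN_{i,j}\|\le e^h\qquad\text{for all }n\le i\le j\le n+K'h$$
satisfies $\|\cN_{n,j}\|\le e^{h/2-\lambda(j-n)/2}$ for $n\le j\le n+K'h/2$.
\end{prop}
\begin{proof}
Put $n_0=n$, so that $n_m=n+K'h$, and put $n'=n+K'h/2$. Note that $\Lambda\le e^{h/180}$. Fix a coordinate vector $v\in\R^N$. For each amplitude $\rho=\eta^2e^{-q}$, $0\le q\le\lceil2Lm\ell\rceil$, consider the unfolding with $P=1$ which equals $G_j(p)$ for $j<n$, and $f^{j-n}(G_n(p)+\rho sv)$ for $j\ge n$. If $p$ is as in the statement, then $(p,0)$ is admissible for every $\rho$.

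In a stopped box with terminal time $n_i$, we have $\partial_s\hG_{n_i}=\rho Df^{i\ell}v+\partial_y\hG_{n_i}w$ for some vector $w$. Applying $\pi$ gives $\eta|w|\le\rho\Lambda^i$. So $|\partial_s\hG_{n_i}|\le2\rho\Lambda^{i+10}$, and (B3) implies
\begin{equation}\label{eq:rho}
\rho\ge\Lambda^{-i-26}.
\end{equation}
In particular, all boxes are full for the smallest amplitude.

For each amplitude and each stopped box, discard the points $\varphi(y,0)$ such that $y$ is within $\Lambda^{-1}$ of $\partial I^k$, or such that $|\partial_s\hG_{n_i}(y,s)|<\Lambda^{-15}$ for all $|s|\le1/e$. By (B3), the discarded measure is at most $e^{-ch}$. Let $p$ be a remaining point as in the statement. Let $\rho$ be the largest amplitude for which $(p,0)$ lies in a full box, say $(p,0)=\Phi(y,0)$. Put
$$\xi_j(s)=\hG_j(y,s)-G_j(p).$$
By (B1) and \eqref{E},
\begin{equation}\label{eq:first}
|\xi_j|\le Ce^{-\lambda(j-n)}\qquad\text{for }n\le j\le n'.
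\end{equation}

\emph{Step 1: $Z(s):=\max_{n'\le j\le n_m}|\xi_j(s)|\le2e^{-5h}$.} Put $\Delta=e^{-8h}+Z^2$. We have $|\xi_{n'}|\le Ce^{-8h}$ and $\xi_{j+1}=Df(G_j(p))\xi_j+O(Z^2)$. By the hypothesis on $\cN$, there are $\tau_j\in V_j$ with $|\xi_j-\tau_j|\le Che^h\Delta$. Consequently $|\tau_{j+1}-Df\,\tau_j|\le Che^h\Delta$. By (B1) and (B2), $\pi\xi_{n_m}=0$, and $|\tau|\le\Lambda^{10}|\pi\tau|$ on $V_{n_m}$. So $|\tau_{n_m}|\le C\Lambda^{10}he^h\Delta$. By Lemma~\ref{lem:depth} (iii), backward derivatives along the planes $V_j$ have norm at most $e^h$. Solving backwards for $\tau_j$, we obtain
$$Z\le Ch^2\Lambda^{10}e^{2h}\Delta\le e^{-5h}+e^{3h}Z^2.$$
Since $Z$ is continuous and $Z(0)=0$, the claim follows.

\emph{Step 2: $\rho\ge e^{-h/3}$.} This is clear if $\rho=\eta^2$. Otherwise, for the amplitude $e\rho$ we have $(p,0)=\Phi'(y',0)$ for a stopped box $\Phi'$. Let $n_i$ be its terminal time and $\hG'_j$ its maps. We claim that $\sup|\xi_{n_i}|\ge\Lambda^{-26}$.

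Suppose not. In the unfolding of amplitude $e\rho$, the orbits defining $\xi$ are represented by the path $s\mapsto(\varphi(y,es),s)$, $|s|\le1/e$. By (B2) and uniqueness of lifts, this path equals $\Phi'(Y(s),s)$ with $|Y(s)-y'|\le\Lambda^{-16}$; here we use that $y'$ is not close to $\partial I^k$. Hence $|\hG'_{n_i}(y',s)-G_{n_i}(p)|\le2\Lambda^{-16}$ for $|s|\le1/e$. By \eqref{eq:int1} and (B2), $|\partial_s\hG'_{n_i}(y',s)|\le C\Lambda^{-16}$ for these $s$. So $p$ was discarded, a contradiction.

By Step 1 we have $n_i\le n'$, and then \eqref{eq:first} gives $i\le27L/\lambda$. By \eqref{eq:rho}, applied to $e\rho$, we get $\rho\ge\Lambda^{-60L/\lambda}\ge e^{-h/3}$.

Finally, $\xi_j'(0)=\rho Df^{j-n}v$ modulo $V_j$. By \eqref{eq:int2} and \eqref{eq:first}, the class of $Df^{j-n}v$ has norm at most $Ce^{h/3-\lambda(j-n)/2}$ for $n\le j\le n'$. We apply this to the $N$ coordinate vectors.
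\end{proof}

\subsection{All scales}
Put $\kappa=\lambda^2/(12800L)$. Let $\cR_t(S)$ be the set of pairs $(x,V)$, with $x\in X$ and $V$ a $k$-plane, such that for all $0\le i\le j\le S$ the following holds. The space $V_j=Df^j(x)V$ has dimension $k$, and both the inverse of $Df^{j-i}:V_i\to V_j$ and the induced map $\R^N/V_i\to\R^N/V_j$ have norm at most
$$e^{t+\kappa j-\lambda(j-i)/4}.$$
These sets are compact. Put $\cR_t=\bigcap_S\cR_t(S)$.

\begin{prop}\label{prop:pesin}
For a tame sequence there are $C,c>0$, depending only on $r$, $C_1$ and $c_1$, such that for each $t$, all large $H$, and $H\le n<T$,
$$\Leb\{p\in E:\ \dep_n(p)>t\ \text{ or }\ (G_n(p),V_n)\notin\cR_t(\sqrt H)\}\le Ce^{-ct}+CH^{-3}.$$
\end{prop}
\begin{proof}
We may assume that $t$ is large. Consider the scales $h=J_12^q$, from the one in $[t,2t)$ up to the one in $[H,2H)$. For each of them, discard the exceptional sets of Proposition~\ref{prop:scale} for all starting times in $[n,n+K'h]$. Discard also the points with $\dep_j\ge\beta h/J_1$ for some $j\in[n,n+2K'h]$. By (T1), the discarded measure is at most $Ce^{-ct}+CH^{-4}$.

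At a remaining point of $E$, consider the statement
$$\|\cN_{i,j}\|\le e^h\qquad\text{whenever }n\le i\le j\le n+2K'h\text{ and }j-i\le K'h.$$
It holds at the largest scale, by (T2). If it holds at scale $h$, then Proposition~\ref{prop:scale} applies at every starting time in $[n,n+K'h]$ and gives it at scale $h/2$. So the conclusion of that proposition holds at time $n$ at every scale. For $j-n\ge K'h/4$ we have $h/2\le\lambda(j-n)/8$. Choosing the smallest scale with $j-n\le K'h/2$, we obtain
$$\|\cN_{n,j}\|\le e^{t-\lambda(j-n)/4}\qquad\text{for }0\le j-n\le H.$$
Apply this at each time $n+i$, $0\le i\le\sqrt H$, with $t+\kappa i$ in place of $t$. This gives the normal estimates in the definition of $\cR_t(\sqrt H)$. Finally, discard the points with $\dep_{n+j}>t/2+\kappa j$ for some $0\le j\le\sqrt H$. Lemma~\ref{lem:depth} (iii) gives the tangential estimates. The discarded measures add up to the stated bound.
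\end{proof}

\section{Hyperbolic SRB measures}\label{sec:srb}

\subsection{Volume of stable sets}
The next lemma is the part of absolute continuity that we need. We include a proof because $Df$ may be singular.

\begin{lemm}\label{lem:stable}
For each $t$ and each $\vartheta>0$ there is $v(t,\vartheta)>0$ with the following property. Let $\sigma:I^k\to X$ satisfy $[\sigma]_2\le1$ and $\con(D\sigma)\ge e^{-5t}$. Let $Y\subset I^k$ be a Borel set with $\Leb(Y)\ge\vartheta$, such that $(\sigma(p),\im D\sigma(p))\in\cR_t$ for $p\in Y$. Then the points of $\widetilde U$ which are forward asymptotic to a point of $\sigma(Y)$ contain a set of volume at least $v(t,\vartheta)$.
\end{lemm}
\begin{proof}
Replace $Y$ by a compact subset of measure at least $\vartheta/2$, at distance at least $\vartheta/(4N)$ from $\partial I^k$. Let $\ell_0$ be an integer, large in terms of $t$ and $\vartheta$. Put
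$$\ell_i=\Big\lceil\ell_0\Big(1+\frac\lambda{200L}\Big)^i\Big\rceil,\quad n_0=0,\quad n_{i+1}=n_i+\ell_i,\quad\Lambda_i=e^{L\ell_i},\quad\eta_i=\Lambda_i^{-10}.$$
By the choice of $\kappa$, we have $t+\kappa n_{i+1}\le\lambda\ell_i/8$. Also $\Lambda_{i+1}/\Lambda_i\le Ce^{\lambda\ell_i/200}$. Put $G_j(p,s)=f^j(\sigma(p)+\eta_0^2s)$ for $s\in I^N$.

For $p\in Y$ we repeat the graph transform of \S\ref{sec:box} at $(p,0)$, with $\eta_i$ in place of $\eta$ in \eqref{eq:chi}, keeping track only of first derivatives in $y$. In \eqref{eq:block} we now have
$$\|\mA^{-1}\|\le\tfrac14,\qquad\|\mB\|\le C\Lambda_i^{21/20},\qquad\|\mC\|\le Ce^{-3\lambda\ell_i/40},\qquad|R|,\|DR\|\le\Lambda_i^{-4}.$$
The inverse function theorem gives $\Phi_0$, with almost constant Jacobian, such that the bounds
$$|u_i|,\ \|\partial_yu_i\|\le\Lambda_i^{-2}$$
hold for $i=0$. Suppose that they hold for some $i$. By \eqref{eq:wv}, $|w|$ and $\|\partial_yw\|$ are at most $\Lambda_i^{-1/2}$, so \eqref{eq:Psi} can be solved, and
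$$|u_{i+1}|,\ \|\partial_yu_{i+1}\|\le C\big(e^{-3\lambda\ell_i/40}\Lambda_i^{-2}+\Lambda_i^{-4}\big)\le\Lambda_{i+1}^{-2}.$$
Thus for every $i\ge1$ we obtain a section $\Phi_i$ of $\eta_i^{-1}\pi_iG_{n_i}$ at $(p,0)$. By \eqref{eq:DPsi}, its Jacobian varies by a factor at most $2$, since $\sum\Lambda_i^{-1/2}$ is small. Each point $(p',s)$ of its image satisfies
\begin{equation}\label{eq:shadow}
|G_j(p',s)-G_j(p,0)|\le e_j\qquad\text{for }j\le n_i,
\end{equation}
where $e_j=C\Lambda_{i'}\eta_{i'}$ for $n_{i'}\le j<n_{i'+1}$. Note that $e_j\to0$.

Fix $s$, and let $Y_i(s)$ be the set of $p'$ satisfying \eqref{eq:shadow} for some $p\in Y$. By Lemma~\ref{lem:cover}, applied for each projection, $\Leb(Y_i(s))\ge\vartheta/C$. These sets are compact and decreasing, so their intersection has measure at least $\vartheta/C$. For $p'$ in the intersection, compactness of $Y$ shows that $\sigma(p')+\eta_0^2s$ is asymptotic to a point of $\sigma(Y)$. By Fubini's theorem, for some $p'$ this happens for a set of $s$ of measure at least $\vartheta/C$.
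\end{proof}

\subsection{Limit measures}
Let $\cD_t$ be the closure, in the product of the $C^{r-1}$ topologies, of the set of sequences $\sigma=(\sigma_j)_{j\le0}$ of maps $I^k\to\overline U$ with $[\sigma_j]_r\le\delta_r$ and $\con(D\sigma_0)\ge e^{-5t}$. It is compact and metrizable. We call $\sigma\in\cD_t$ an \emph{unstable disc} if $f\circ\sigma_{j-1}=\sigma_j$ for all $j$. In this case $\diam\sigma_j(I^k)\le Ce^{-\lambda|j|}$, by \eqref{E}.

\begin{prop}\label{prop:limit}
Let $r\ge r_1$, and let $\nu$ be a limit measure of a tame sequence. Then $\nu=\sum a_\mu\mu$, an at most countable sum of ergodic, hyperbolic, physical SRB measures with weights $a_\mu>0$. Moreover:
\begin{enumerate}
\item[(i)] For each $\mu$ in the sum there are $t$, an unstable disc $\sigma\in\cD_t$, and a set $Y\subset I^k$ of positive measure, such that for $y\in Y$ the point $\sigma_0(y)$ lies in the basin of $\mu$ and $(\sigma_0(y),\im D\sigma_0(y))\in\cR_t$.
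\item[(ii)] There is $v_0>0$, depending only on $r$, $C_1$ and $c_1$, such that the measures whose basins in $\widetilde U$ have volume less than $v_0$ have total weight at most $1/2$.
\end{enumerate}
\end{prop}
\begin{proof}
The measure $\nu$ is invariant. Let $\hat\nu$ be its lift to the space of backward orbits, and let $|\nu|$ be its mass. Fix a large $t$.

For each $n\in[H,T)$, cover $\{\dep_n\le t\}$ by the charts of Lemma~\ref{lem:cells}. Each chart $\phi$ gives an element $(G_{n+j}\circ\phi)_{j\le0}$ of $\cD_t$, completed by constant maps for $j<-n$. Assign each point $p\in E$ outside the exceptional set of Proposition~\ref{prop:pesin} to the first chart containing it, and record this element of $\cD_t$ together with $\phi^{-1}(p)$. Averaging over $p$ and $n$, we get a measure on $\cD_t\times I^k$. The charts have bounded distortion and multiplicity, so this measure is at most $q\times\Leb$, where $q$ has mass at most a constant $C_2$ depending only on $N$.

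Pass to a subsequence along which these measures converge. We obtain $\zeta\le q\times\Leb$, of mass at least $|\nu|-Ce^{-ct}$, where $q$ has mass at most $C_2$ and is carried by unstable discs. For $\zeta$-almost every $(\sigma,y)$ we have $(\sigma_0(y),\im D\sigma_0(y))\in\cR_t$. The image of $\zeta$ under $(\sigma,y)\mapsto(\sigma_j(y))_{j\le0}$ is at most $\hat\nu$.

For $\hat\nu$-almost every orbit, the forward and backward empirical measures converge to the same ergodic measure, and the forward Lyapunov exponents are those of this measure. All orbits in one unstable disc are backward asymptotic. So this ergodic measure depends only on $\sigma$, and we call it $\mu_\sigma$. Let $Y_\sigma$ be the set of $y$ at which the density of $\zeta$ is positive and all these almost sure properties hold. For $\zeta$-almost every $(\sigma,y)$ we have $\Leb(Y_\sigma)>0$.

For such $\sigma$, the measure $\mu_\sigma$ is physical, by Lemma~\ref{lem:stable}. At a point of $\cR_t$, the derivative $Df^n$ expands a $k$-plane exponentially, and is exponentially close to a map of rank $k$. So $\mu_\sigma$ has $k$ positive exponents, and the others are negative.

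There are at most countably many physical measures. Letting $t\to\infty$, we see that $\nu$ is carried by the basins of the measures $\mu_\sigma$. This gives the decomposition and (i). If $a_\mu>0$, then for large $t$ the restriction of $\zeta$ to $\{\mu_\sigma=\mu\}$ is non-zero, and its image is at most $a_\mu\hat\mu$. So $\mu$ is an SRB measure.

For (ii), fix $t$ with $Ce^{-ct}\le1/4$, and put $\vartheta=1/(4C_2)$. The discs with $\Leb(Y_\sigma)<\vartheta$ carry $\zeta$-mass at most $1/4$. So we may take $v_0=v(t,\vartheta)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:srb}}
Let $\cS$ be the set of all measures $\mu$ which occur in Proposition~\ref{prop:limit}, for some $k$, some $r>r_1$ and some tame sequence. It remains to show that $\cS$ is finite.

Given $\mu\in\cS$, take $t$, $\sigma$ and $Y$ as in part (i) of that proposition. Restrict $\sigma$ to a small cube about a density point of $Y$, and rescale. We may then assume that $\Leb(Y)\ge3/4$, that $[\sigma_j]_{r_1}<\delta_{r_1}$ for all $j$, and that $\sigma_0$ is an immersion. From now on we use the smoothness $r_1$.

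For large $H$, the family
$$\sigma_{-H},\dots,\sigma_0,\ f\circ\sigma_0,\ f^2\circ\sigma_0,\dots$$
is $(H/K)$-regular at time $H$. Put $G_j=f^j\circ\sigma_0$, $E=Y$ and $T=2H$. Theorem~\ref{thm:growth} gives (T1) for large $H$, with constants $C_1$ and $c_1$ which do not depend on $\mu$. Since $\kappa(2+5K')<1$, the definition of $\cR_t$ gives (T2) for large $H$. So this sequence is tame, and its limit measure is $\Leb(Y)\mu$.

By Proposition~\ref{prop:limit} (ii), the basin of $\mu$ in $\widetilde U$ has volume at least a positive constant independent of $\mu$. The basins are disjoint and $\widetilde U$ is bounded, so $\cS$ is finite.\qed

\end{document}
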